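\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Id}{\operatorname{Id}}

\title{Descent of entropy gaps in high dimensional expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oppenheim's trickle-down theorem bounds the spectral gaps of all links of a simplicial complex in terms of its $1$-dimensional links. We prove descent theorems for relative entropy, answering a question of Guo and Mousa. Entropy contraction in the $1$-dimensional links, with error $c/n$, gives entropy contraction of optimal order for the down-up walk on any $n$-dimensional complex with connected links. For partite complexes we prove a sharp theorem that covers variance and entropy at once: hypercontractivity descends with exactly Oppenheim's constants, and every block dynamics contracts at least as fast as in a Gaussian model. We also show that the word-for-word entropy analogue of Oppenheim's theorem is false, and we find the exact descent law for $3$-partite complexes.
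\end{abstract}

\section{Introduction}

Let $G$ be a finite connected weighted graph and let $(v_0,v_1)$ be a random edge. The spectral gap of $G$ is the best constant $\lambda$ such that every function $f$ on the edges satisfies
$$\lambda \Var f\le \E\Var(f\mid v_0)+\E\Var(f\mid v_1).$$
Replacing the variance by the entropy $\Ent f=\E f\log f-\E f\log \E f$ gives a stronger inequality, which controls hypercontractivity and gives much better mixing times. This paper studies how that inequality passes from the $1$-dimensional links of a complex to the other links.

Let $X$ be a finite pure $n$-dimensional simplicial complex, weighted by a strictly positive probability measure $\mu$ on its set $X^{(n)}$ of $n$-simplices. Each link $X_\tau$, including $X_\emptyset=X$, carries the conditional measure. In the $1$-skeleton $G(X)$, an edge is weighted by the probability that the random simplex contains it. We say that $X$ has \emph{connected links} if $G(X_\tau)$ is connected whenever $\dim X_\tau>0$.

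Put $I=\{0,\dots,n\}$. Let $(v_i)_{i\in I}$ be the vertices of a $\mu$-random simplex, listed in uniformly random order or, in statements about $(n+1)$-partite complexes, listed by sides. For $S\subseteq I$, let $E_S$ be the conditional expectation given $(v_i)_{i\notin S}$. Let $\Phi(t)$ be either $t^2$ or $t\log t$, and for $f\geq 0$ put
$$H(f)=\E\Phi(f)-\Phi(\E f),\qquad D_S(f)=H(f)-H(E_Sf).$$
Thus $H$ is either $\Var$ or $\Ent$, and we use these names as subscripts in place of $\Phi$. We write $E_i,D_i,D_{ij}$ for $E_{\{i\}},D_{\{i\}},D_{\{i,j\}}$.

\begin{definition}
The \emph{$\Phi$-gap} $\lambda_\Phi(X)$ is the supremum of all $\lambda$ such that
$$\lambda H(f)\le\sum_{i\in I}D_i(f)\qquad\text{for every } f:X^{(n)}\to[0,\infty).$$
\end{definition}

By convexity, one step of the down-up walk $\frac1{n+1}\sum_iE_i$ multiplies $H$ by at most $1-\lambda_\Phi(X)/(n+1)$. If $\lambda_{\Var}(X)$ is bounded below, the walk mixes in $O(n\log(1/\min\mu))$ steps. If $\lambda_{\Ent}(X)$ is bounded below, it mixes in $O(n\log\log(1/\min\mu))$ steps.

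Put $F(x)=2-\frac1x$. Oppenheim \cite{Opp} proved that if $X$ has connected links and every $1$-dimensional link has $\lambda_{\Var}\ge\lambda>\frac{n-1}n$, then every link of dimension $d$ satisfies
\begin{equation}\label{opp}
\lambda_{\Var}(G(X_\tau))\ge F^{d-1}(\lambda),
\end{equation}
where the exponent denotes iteration. Together with \cite{AL}, this gives $\lambda_{\Var}(X_\tau)\ge1-d(1-\lambda)$. For partite complexes, versions with a separate bound for each pair of sides were proved in \cite{AO,LLO,LO}. The sharp gap of the down-up walk in that setting was found by Chen and Liu \cite{CL} and, as reported there, independently by Guo and Zhang. Leake and Li \cite{LL} then proved that a Gaussian model is extremal for all dynamics on disjoint blocks.

All these results concern the variance. The local-to-global theorem for entropy \cite{CLV,GM} needs a hypothesis on the links of \emph{every} dimension, and Guo and Mousa \cite{GM} asked for an entropy analogue of \eqref{opp}. The case $\lambda=1$ is known from the work of Cryan, Guo and Mousa \cite{CGM} on log-concave measures. Our first theorem answers the question.

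\begin{theorem}\label{thmA}
Let $X$ have connected links, let $0<\lambda\le1$, and assume that every $1$-dimensional link has $\lambda_{\Ent}\ge\lambda$. Let $X_\tau$ be a link of dimension $d\ge2$.
\begin{enumerate}
\item $\lambda_{\Ent}(X_\tau)\ge 1-2d\,\dfrac{1-\lambda}{\lambda}$.
\item If $\lambda>1-\frac1{2^d-1}$, then $\lambda_{\Ent}(G(X_\tau))\ge F_1^{d-1}(\lambda)$, where $F_1(x)=3-\frac2x$.
\item If $X$ is partite, then $\lambda_{\Ent}(X_\tau)$ and $\lambda_{\Ent}(G(X_\tau))$ are both at least $2\lambda^d-1$.
\end{enumerate}
\end{theorem}

No bound on degrees or weights is assumed. When the vertex weights in the $1$-dimensional links are bounded below, the hypothesis follows from a spectral one (Lemma \ref{spec}).

Sharp constants come from a finer invariant of the $1$-dimensional links, a law of cosines for $H$.

\begin{definition}
The \emph{$\Phi$-correlation} $\rho_\Phi(v_0,v_1)$ of two random variables is the least $\rho\in[0,1]$ such that every function $f\ge0$ of $(v_0,v_1)$ satisfies
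$$(1-\rho^2)H(f)\le D_0(f)+D_1(f)+2\rho\sqrt{D_0(f)D_1(f)}.$$
For a bipartite graph $G$, we write $\rho_\Phi(G)$ for the $\Phi$-correlation of the two ends of a random edge, listed by sides.
\end{definition}

For a bipartite graph with at least two edges, $\rho_{\Var}=1-\lambda_{\Var}$. The number $\rho_{\Ent}$ is the least $\rho$ for which the pair satisfies all the hypercontractive inequalities of two Gaussians with correlation $\rho$ (Lemmas \ref{dual} and \ref{forms}).

For a positive definite $I\times I$ matrix $C$, put
$$R_{ij}(C)=\frac{(C^{-1})_{ij}}{\sqrt{(C^{-1})_{ii}(C^{-1})_{jj}}},$$
and let $P_S$ be the projection of $\R^I$ onto $\R^S$ that is orthogonal for $\langle x,y\rangle_C=x^TCy$.

\begin{theorem}\label{thmB}
Let $X$ be $(n+1)$-partite with connected links. Let $\Gamma=(\gamma_{ij})$ be a symmetric non-negative matrix with zero diagonal such that $C=\Id-\Gamma$ is positive definite. Assume that every $1$-dimensional link lying in the sides $i,j$ has $\rho_\Phi\le\gamma_{ij}$. Then:
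\begin{enumerate}
\item $\rho_\Phi(v_i,v_j)\le R_{ij}(C)$ for all $i\ne j$.
\item For all weights $w_S\ge0$, $S\subseteq I$, and all $f\ge0$,
$$\sum_Sw_SD_S(f)\ge\lambda_{\min}\Big(\sum_Sw_SP_S\Big)H(f).$$
In particular $\lambda_\Phi(X)\ge\lambda_{\min}(C)$.
\end{enumerate}
The same holds in each link, with the corresponding principal submatrix of $C$. Both bounds are optimal for every $\Gamma$, $i,j$, $w$ and both choices of $\Phi$.
\end{theorem}

For the variance, Theorem \ref{thmB} contains the partite case of \eqref{opp}, the bound of \cite{CL}, and the block theorem of \cite{LL} for finite spin spaces. It also allows overlapping blocks with arbitrary weights. For the entropy, it gives the optimal constant in every block factorization inequality. Caputo and Salez \cite{CS} obtained sharp factorizations of this type, for instance for Gaussian free fields, from a different hypothesis based on contractive couplings. For non-partite complexes we get Oppenheim's function $F$ itself.

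\begin{corollary}\label{cor}
Let $X$ have connected links and let $\frac{n-1}n<\lambda\le1$. Assume that the uniformly oriented random edge of each $1$-dimensional link has $\rho_\Phi\le1-\lambda$. Then in each link $X_\tau$ of dimension $d\geq 1$ the uniformly oriented random edge has $\rho_\Phi\le1-F^{d-1}(\lambda)$, and $\lambda_\Phi(X_\tau)\ge1-d(1-\lambda)$.
\end{corollary}

One would like \eqref{opp} to hold for entropy under the hypothesis of Theorem \ref{thmA} alone. This is false in every dimension $n\geq2$, and for $n=2$ even the threshold $\lambda>\frac12$ is wrong.

\begin{theorem}\label{thmC}
Let $\mathcal X(n,\lambda)$ be the class of $(n+1)$-partite $n$-dimensional complexes that satisfy the hypothesis of Theorem \ref{thmA}.
\begin{enumerate}
\item For $2-\sqrt2\le\lambda<1$,
$$\inf_{X\in\mathcal X(2,\lambda)}\lambda_{\Ent}(G(X))=F_2(\lambda):=\frac{2(4\lambda-\lambda^2-2)}{\lambda(3-\lambda)}.$$
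At $\lambda=2-\sqrt2$, both $\lambda_{\Ent}(G(X))$ and $\lambda_{\Ent}(X)$ can be arbitrarily small.
\item For every $n\ge2$, as $\gamma\to0$,
$$\inf_{X\in\mathcal X(n,1-\gamma)}\lambda_{\Ent}(G(X))\le1-\frac{n+1}2\gamma+O_n(\gamma^2),$$
whereas $F^{n-1}(1-\gamma)=1-\gamma+O_n(\gamma^2)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The order $1/n$ in Theorem \ref{thmA}(1) is optimal. Indeed, the examples for Theorem \ref{thmB} show that $\lambda_{\Ent}(X)$ has no positive lower bound when $1-\lambda\ge1/n$. So the critical value of $1-\lambda$ lies in $[\frac1{2n+1},\frac1n]$ for general complexes, and in $[1-2^{-1/n},\frac1n]$ for partite ones. We have not determined it for $n\ge3$, nor for non-partite complexes with $n=2$. We also do not know whether the exponential loss in Theorem \ref{thmA}(2) can be avoided for non-partite complexes.
\end{remark}

\textbf{Structure of this paper.} Section 2 collects the basic inequalities, and Section 3 treats localization and connectivity. Section 4 proves descent in general complexes and Section 5 in partite ones. Section 6 deals with block dynamics. Section 7 contains the examples.

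\section{Framework}

\subsection{Entropy and duality}

All random variables take finitely many values. Unless stated otherwise, functions are non-negative. When $f$ is fixed, we write $H[Y]=H(\E[f\mid Y])$. Jensen's inequality gives $0\le H[Y]\le H[Y,Z]\le H(f)$. The chain rule says that $H[W,Y]-H[W]$ is the average, over the values of $W$, of $H[Y]$ computed for the conditional law. For $S\subseteq T$ we have $D_S\le D_T$ and $D_T(E_Sf)=D_T(f)-D_S(f)$. Hence
\begin{equation}\label{swap}
D_i(E_jf)\le D_{ij}(E_jf)=D_{ij}(f)-D_j(f).
\end{equation}
Let $\mu(\eta)$ be the probability that the random simplex contains $\eta$. For $f$ on $X^{(n)}$,
\begin{equation}\label{intrinsic}
\sum_iD_i(f)=(n+1)\E\Phi(f)-\sum_{\eta\in X^{(n-1)}}\mu(\eta)\,\Phi(\E[f\mid\eta]).
\end{equation}
So $\lambda_\Phi(X)$ does not depend on how the vertices are listed.

Since $\Ent(1+\varepsilon f)=\frac{\varepsilon^2}2\Var f+O(\varepsilon^3)$, each of our inequalities for $\Ent$ implies the same inequality for $\Var$. We shall also use the Gibbs inequality
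\begin{equation}\label{gibbs}
\E[u\log\phi]\le\Ent u+\log\E\phi\qquad(\E u=1).
\end{equation}
The next lemma is the usual duality of \cite{CC}.

\begin{lemma}\label{dual}
Let $H=\Ent$ and $p,q\ge1$.
\begin{enumerate}
\item We have $\frac1pH[Y]+\frac1qH[Z]\le H[Y,Z]$ for all $f$ if and only if $\E\phi(Y)\psi(Z)\le\|\phi\|_p\|\psi\|_q$ for all $\phi,\psi$.
\item Let $(Y,Z)$ be a uniformly oriented random edge of a graph $G$ and let $a\in[1,2]$. Then $\lambda_{\Ent}(G)\ge2-a$ if and only if $\E\phi(Y)\phi(Z)\le\|\phi\|_a^2$ for all $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume the norm inequality in (1). Given $f(Y,Z)$ with $\E f=1$, take $\phi=\E[f\mid Y]^{1/p}$ and $\psi=\E[f\mid Z]^{1/q}$. By \eqref{gibbs},
$$\tfrac1pH[Y]+\tfrac1qH[Z]=\E[f\log(\phi\psi)]\le H(f)+\log\E\phi\psi\le H(f).$$
Conversely, given $\phi,\psi>0$, take $f=\phi\psi/\E\phi\psi$. Then
$$\log\E\phi\psi=\E[f\log(\phi\psi)]-H(f)\le\tfrac1p\big(\E[f\log\phi^p]-H[Y]\big)+\tfrac1q\big(\E[f\log\psi^q]-H[Z]\big),$$
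which is at most $\log(\|\phi\|_p\|\psi\|_q)$ by \eqref{gibbs}.

In (2), the bound on the gap says that $H[Y]+H[Z]\le aH(f)$ for symmetric $f$. The same argument applies, because it matches symmetric $f$ with $\phi=\psi$.
\end{proof}

We use the following inequality of Ricard and Xu \cite{RX}: for real $\phi$ and $1<a\le2$,
\begin{equation}\label{rx}
(\E\phi)^2+(a-1)\|\phi-\E\phi\|_a^2\le\|\phi\|_a^2.
\end{equation}

\begin{lemma}\label{spec}
Suppose that every vertex of the graph $G$ has stationary probability at least $\theta$ and that $\lambda_{\Var}(G)\ge1-\theta\gamma$, where $0<\gamma\le1$. Then $\lambda_{\Ent}(G)\ge1-\gamma$.
\end{lemma}

\begin{proof}
Put $a=1+\gamma$ and $\xi=\phi-\E\phi$. Since $\|\xi\|_\infty\le\theta^{-1/a}\|\xi\|_a$, we have $\theta\|\xi\|_2^2\le\|\xi\|_a^2$. So $\E\phi(Y)\phi(Z)\le(\E\phi)^2+\theta\gamma\|\xi\|_2^2\le\|\phi\|_a^2$ by \eqref{rx}. Apply Lemma \ref{dual}.
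\end{proof}

\subsection{Correlation}

The set of pairs $(1/p,1/q)$ for which the inequality in (3) below holds is the $\Phi$-ribbon of Beigi and Gohari \cite{BG}.

\begin{lemma}\label{forms}
For $(v_0,v_1)=(Y,Z)$ and $\rho\in[0,1]$, the following are equivalent:
\begin{enumerate}
\item $\rho_\Phi(Y,Z)\le\rho$;
\item $(1-\rho^2)H(f)\le(1+\rho t)D_0(f)+(1+\rho/t)D_1(f)$ for all $t>0$ and all $f(Y,Z)$;
\item $\frac1pH[Y]+\frac1qH[Z]\le H[Y,Z]$ for all $f$ and all $p,q\ge1$ with $(p-1)(q-1)\ge\rho^2$.
\end{enumerate}
For a bipartite graph, $1-\rho_\Phi^2\geq\min\{1,\lambda_\Phi\}\geq 1-\rho_\Phi$. Finally, $\rho_{\Var}(Y,Z)$ is the maximal correlation of $Y$ and $Z$.
\end{lemma}

\begin{proof}
Minimizing over $t$ shows that (1) and (2) are equivalent. Put $p=1+\rho t$ and $q=1+\rho/t$, so that $p+q-1+\rho^2=pq$. Substituting $D_0=H(f)-H[Z]$ and $D_1=H(f)-H[Y]$ turns (2) into (3) for these exponents. Increasing $p$ or $q$ only weakens (3).

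The comparison with $\lambda_\Phi$ follows by dropping the square root in the definition, and by taking $t=1$ in (2). For the variance, (3) is dual to $\Var(\phi(Y)+\psi(Z))\le p\Var\phi+q\Var\psi$ for real $\phi,\psi$. This holds exactly when the maximal correlation is at most $\sqrt{(p-1)(q-1)}$.
\end{proof}

\section{Links of $X$}

\subsection{Localization}

Conditioned on $(v_i)_{i\notin T}$, the tuple $(v_i)_{i\in T}$ is the random simplex of a link. By the chain rule, a linear inequality between the $D_S$, $S\subseteq T$, that holds in all these links also holds in $X$. In particular, the hypothesis of Theorem \ref{thmA} gives, for every $f$ on $X^{(n)}$,
\begin{equation}\label{local}
D_{ij}(f)\le(1+\beta)\big(D_i(f)+D_j(f)\big),\qquad\beta=\frac{1-\lambda}\lambda .
\end{equation}
The hypotheses of our theorems pass to links. It is therefore enough to prove their conclusions for $\tau=\emptyset$.

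If $X$ is partite, let $G_{ij}$ be the bipartite graph spanned by the sides $i$ and $j$.

\begin{lemma}\label{sides}
If $X$ is partite, then $\lambda_{\Ent}(G_{ij})\ge\lambda_{\Ent}(X)$. If $\lambda_{\Ent}(G_{ij})\ge\lambda$ for all $i\neq j$, where $0\leq\lambda\le1$, then $\lambda_{\Ent}(G(X))\ge\lambda$.
\end{lemma}

\begin{proof}
For $f=f(v_i,v_j)$ we have $D_k(f)=0$ when $k\ne i,j$. Also $D_i(f)\le H(f)-H[v_j]$ and $D_j(f)\le H(f)-H[v_i]$. This proves the first claim.

For the second, put $a=2-\lambda$ and $N_i=\|\phi(v_i)\|_a$. By Lemma \ref{dual}(1), $\E\phi(v_i)\phi(v_j)\le N_iN_j$. The average of $N_iN_j$ over $i\ne j$ is at most $(\frac1{n+1}\sum_iN_i)^2\le\|\phi\|_a^2$. Apply Lemma \ref{dual}(2).
\end{proof}

\subsection{Connectivity}

A \emph{gallery} is a sequence of $n$-simplices in which consecutive terms share an $(n-1)$-face.

\begin{lemma}\label{conn}
If $X$ has connected links, then any two $n$-simplices are joined by a gallery. If $X$ is also partite, then $\lambda_\Phi(G_{ij})>0$ and $\rho_\Phi(v_i,v_j)<1$ for all $i\ne j$.
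\end{lemma}

\begin{proof}
By induction on $n$, two simplices with a common vertex are joined by a gallery through that vertex. Since $G(X)$ is connected, the first claim follows. Projecting galleries to two sides shows that $G_{ij}$ is connected, so $\lambda_{\Var}(G_{ij})>0$.

On a probability space whose atoms have mass at least $\theta$,
$$\Var\sqrt f\le\Ent f\le\frac{\Var f}{\E f}\le\frac4\theta\Var\sqrt f .$$
Apply the left inequality to the conditional laws and the other two to the whole graph. This gives $\lambda_{\Ent}(G_{ij})>0$. Lemma \ref{forms} then gives $\rho_\Phi<1$.
\end{proof}

\section{Entropy gaps of links}

In this section $H=\Ent$. We begin with one step of descent for $1$-skeletons.

\begin{lemma}\label{onestep}
Let $n\ge2$ and let $G(X)$ be connected. If $\lambda_{\Ent}(G(X_v))\ge\lambda$ for every vertex $v$, where $\frac23<\lambda\le1$, then $\lambda_{\Ent}(G(X))\ge3-\frac2\lambda$.
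\end{lemma}

\begin{proof}
By continuity we may assume that $\lambda<1$. Put $a=2-\lambda$ and $b=\frac2\lambda-1$. Then $1<a<b<2$ and $\frac2a=1+\frac1b$. Let $T$ be the random walk operator of $G(X)$. Let $\phi\ge0$ maximize $\langle\phi,T\phi\rangle$ subject to $\|\phi\|_b=1$, and call the maximum $\Lambda$. By Lemma \ref{dual} it suffices to show that $\Lambda=1$.

The Lagrange condition is $T\phi=\Lambda\phi^{b-1}$, so $\phi>0$ by connectivity. Lemma \ref{dual} in the link of $v_0$, followed by H\"older's inequality in that link, gives
\begin{equation}\label{holder}
\E[\phi(v_1)\phi(v_2)\mid v_0]\le\big(T\phi^a\big)^{2/a}(v_0)\le T\phi(v_0)\,\big(T\phi^b\big)^{1/b}(v_0).
\end{equation}
Averaging over $v_0$ and using H\"older's inequality again,
$$\Lambda\le\|T\phi\|_{b/(b-1)}\,\|\phi\|_b=\Lambda .$$
So equality holds in \eqref{holder} at every vertex. Equality in its second step forces $\phi$ to be constant on the link of $v_0$. Every edge lies in the link of some vertex, so $\phi$ is constant and $\Lambda=1$.
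\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(2)]
Iterate Lemma \ref{onestep}. With $\gamma_l=1-F_1^l(\lambda)$ and $\lambda<1$ we have $1+1/\gamma_l=2^{-l}(1+1/\gamma_0)$. So the assumption on $\lambda$ gives $F_1^l(\lambda)>\frac23$ for $l\le d-2$. The case $\lambda=1$ is immediate.
\end{proof}

Theorem \ref{thmA}(1) avoids the iteration. We test the Euler--Lagrange equation of an extremal function against the generator of the down-up walk. Extremal functions are used to prove entropy inequalities in \cite{CMS,CS}, and the splitting into pairs of coordinates is the Bochner method of \cite{CDP,CL}. The new point is that \eqref{local} by itself controls the cross terms.

\begin{proof}[Proof of Theorem \ref{thmA}(1)]
Suppose that $\lambda_{\Ent}(X)<\kappa<1-2n\beta$. Let $f$ minimize
$$J(f)=\sum_iD_i(f)-\kappa H(f)$$
on the compact set of functions $f\ge0$ on $X^{(n)}$ with $\E f=1$. Then $J(f)<0$, so $f$ is not constant.

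We first show that $f>0$. Otherwise, by Lemma \ref{conn}, $f$ vanishes on some simplex $\sigma$ that shares an $(n-1)$-face with a simplex where $f>0$. Let $z\le n$ be the number of $(n-1)$-faces $\eta\subset\sigma$ with $\E[f\mid\eta]=0$. For $f_\varepsilon=(1-\varepsilon)f+\varepsilon\mathbf 1_\sigma/\mu(\sigma)$, formula \eqref{intrinsic} gives
$$J(f_\varepsilon)-J(f)=(n+1-z-\kappa)\,\varepsilon\log\varepsilon+O(\varepsilon).$$
Since $\kappa<1$, this is negative for small $\varepsilon$, a contradiction.

Put $g_i=\log(f/E_if)$. The function $\sum_j(f-E_jf)$ is defined on unordered simplices and has mean zero. The derivative of $J$ in this direction therefore vanishes:
\begin{equation}\label{EL}
\sum_{i,j}\E[(f-E_jf)g_i]=\kappa\,\mathcal E,\qquad\mathcal E:=\sum_j\E[(f-E_jf)\log f]=\sum_j\E[(f-E_jf)g_j].
\end{equation}
We have $\E[fg_i]=D_i(f)$ and $E_ie^{g_i}=1$. The conditional form of \eqref{gibbs} gives $\E[ug_i]\le D_i(u)$ for every function $u\ge0$ of the ordered simplex. Take $u=E_jf$. For $i=j$ this yields $\E[(f-E_jf)g_j]\ge D_j(f)$, and so
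$$\mathcal E\ge\sum_jD_j(f)>0.$$
The strict inequality holds because $f$ is not constant. For $i\ne j$, using \eqref{swap} and \eqref{local},
$$\E[(f-E_jf)g_i]\ge D_i(f)-D_i(E_jf)\ge D_i(f)+D_j(f)-D_{ij}(f)\ge-\beta\big(D_i(f)+D_j(f)\big).$$
Substituting into \eqref{EL} gives
$$\kappa\mathcal E\ge\mathcal E-2n\beta\sum_iD_i(f)\ge(1-2n\beta)\mathcal E,$$
which contradicts the choice of $\kappa$.
\end{proof}

\section{Entropy gaps of links in partite complexes}

In this section $X$ is $(n+1)$-partite and has connected links.

\subsection{Sweeping through the sides}

\begin{proof}[Proof of Theorem \ref{thmA}(3)]
Let $i_t\in I$ be the residue of $t$ modulo $n+1$. Put $f_0=f$, $f_t=E_{i_t}f_{t-1}$ and $a_t=D_{i_t}(f_{t-1})$ for $t\ge1$, and put $a_t=0$ for $t\le0$. The $E_i$ are orthogonal projections, and by Lemma \ref{conn} their only common fixed vectors are the constants. Hence $f_t\to\E f$ and $\sum_ta_t=H(f)$.

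We have $D_{i_t}(f_t)=0$. For $j\ne i_t$, \eqref{swap} and \eqref{local} give
$$D_j(f_t)\le\lambda^{-1}D_j(f_{t-1})+\beta a_t .$$
Follow the side $i_t$ back to its previous update, or to time $0$. This gives
$$a_t\le\lambda^{-n}D_{i_t}(f)\,\mathbf 1_{\{t\le n+1\}}+\beta\sum_{k=1}^n\lambda^{1-k}a_{t-k}.$$
Summing over $t$, we get $H(f)\le\lambda^{-n}\sum_iD_i(f)+(\lambda^{-n}-1)H(f)$. So $\lambda_{\Ent}(X)\ge2\lambda^n-1$. Lemma \ref{sides} gives the bound for $G(X)$.
\end{proof}

\subsection{Descent of correlations}

Here $\Phi$ is either of our two functions. The next lemma is a nonlinear version of Kassabov's inequality for the angles between three subspaces \cite{Kas}.

\begin{lemma}\label{triangle}
Let $0<\rho_1,\rho_2<1$ and $c_k=\sqrt{1-\rho_k^2}$. Let $r\in[0,1]$ satisfy $r\rho_1c_2<\rho_2c_1$ and $r\rho_2c_1<\rho_1c_2$. Assume that $\rho_\Phi(W,Y)\le\rho_1$ and $\rho_\Phi(W,Z)\le\rho_2$, and that $\rho_\Phi(Y,Z)\le r$ conditionally on each value of $W$. Then
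$$\rho_\Phi(Y,Z)\le\rho:=\rho_1\rho_2+rc_1c_2 .$$
\end{lemma}

\begin{proof}
Fix $t>0$ and put $p=1+\rho t$, $q=1+\rho/t$,
$$a=1+\frac{rtc_2}{c_1},\qquad b=1+\frac{rc_1}{tc_2},\qquad u=1+\frac{t\rho_2}{\rho_1},\qquad u'=1+\frac{\rho_1}{t\rho_2}.$$
The assumptions on $r$ give $u>a$ and $u'>b$. Moreover
$$(a-1)(b-1)=r^2,\qquad\tfrac1u+\tfrac1{u'}=1,\qquad p-a=\rho_1^2(u-a),\qquad q-b=\rho_2^2(u'-b).$$
Let $f=f(Y,Z)$. Apply Lemma \ref{forms}(3) to $(Y,W)$ with the exponents $p/a$ and $u/(u-a)$, and to $(Z,W)$ with the exponents $q/b$ and $u'/(u'-b)$. After rearranging,
$$\frac{H[Y]}p-\frac{H[W]}u\le\frac{H[W,Y]-H[W]}a,\qquad\frac{H[Z]}q-\frac{H[W]}{u'}\le\frac{H[W,Z]-H[W]}b .$$
By the conditional hypothesis and the chain rule, the two right-hand sides add up to at most $H(f)-H[W]$. The terms $H[W]$ cancel, leaving $\frac1pH[Y]+\frac1qH[Z]\le H(f)$. Since $t$ was arbitrary, Lemma \ref{forms} completes the proof.
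\end{proof}

The bound in Lemma \ref{triangle} involves the correlations that we want to estimate. A continuity argument removes this circularity.

\begin{lemma}\label{three}
Let $C=\Id-\Gamma$ be as in Theorem \ref{thmB}, with $I=\{0,1,2\}$. Let $v_0,v_1,v_2$ be random variables. Assume, whenever $\{i,j,k\}=I$, that $\rho_\Phi(v_i,v_j)<1$ and that $\rho_\Phi(v_i,v_j)\le\gamma_{ij}$ conditionally on each value of $v_k$. Then $\rho_\Phi(v_i,v_j)\le R_{ij}(C)$.
\end{lemma}

\begin{proof}
Obtain $C(s)$ from $C$ by replacing each $\gamma_{ij}$, $i\ne j$, with $\gamma_{ij}+s$. Let $s_1>0$ be the first value at which $C(s)$ is singular, and write $R_{ij}(s)=R_{ij}(C(s))$. For $0<s<s_1$ we have $0<R_{ij}(s)<1$, and the formula for partial correlations reads
\begin{equation}\label{partial}
R_{ij}(s)=R_{ik}(s)R_{jk}(s)+(\gamma_{ij}+s)\sqrt{1-R_{ik}(s)^2}\sqrt{1-R_{jk}(s)^2}.
\end{equation}
By the Perron--Frobenius theorem, the kernel of $C(s_1)$ is spanned by a positive vector. Hence $R_{ij}(s)\to1$ as $s\uparrow s_1$. So there are $s\in(0,s_1)$ such that $\rho_\Phi(v_i,v_j)\le R_{ij}(s)$ for all three pairs. Let $s_0$ be their infimum. We must show that $s_0=0$.

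Suppose that $s_0>0$, and fix $i,j,k$. Put $\rho_1=R_{ik}(s_0)$, $\rho_2=R_{jk}(s_0)$ and $r=\gamma_{ij}$. Formula \eqref{partial} for the pair $j,k$ gives $\rho_2\ge\rho_1R_{ij}(s_0)$. Substituting \eqref{partial} for the pair $i,j$ turns this into $\rho_2c_1\ge(r+s_0)\rho_1c_2$. In the same way, $\rho_1c_2\ge(r+s_0)\rho_2c_1$. So Lemma \ref{triangle} applies, and
$$\rho_\Phi(v_i,v_j)\le\rho_1\rho_2+rc_1c_2<R_{ij}(s_0).$$
The inequality is strict for all three pairs, which contradicts the minimality of $s_0$.
\end{proof}

For $T\subseteq I$, let $C_T$ be the principal submatrix of $C$ on $T$. Its inverse $\sum_{m\ge0}\Gamma_T^m$ is entrywise at least the identity.

\begin{proof}[Proof of Theorem \ref{thmB}(1)]
We use induction on $n$. For $n=1$ the claim is the hypothesis. Let $n\ge2$ and fix three indices. Whenever they are labelled $i,j,k$, the induction hypothesis in the link of $v_k$ bounds the conditional $\Phi$-correlation of $(v_i,v_j)$ by $R_{ij}(C_{I\setminus k})\ge0$.

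Let $C'$ be the Schur complement of $C$ onto the three indices, rescaled to have unit diagonal. It is positive definite and $R_{ij}(C')=R_{ij}(C)$. Before rescaling, its $\{i,j\}$ block is the Schur complement of $C_{I\setminus k}$ onto $\{i,j\}$. Hence $C'_{ij}=-R_{ij}(C_{I\setminus k})$. Now apply Lemmas \ref{conn} and \ref{three} with the matrix $C'$.
\end{proof}

\subsection{The exact law in dimension two}

\begin{proposition}\label{dimtwo}
If $X\in\mathcal X(2,\lambda)$ and $2-\sqrt2<\lambda\le1$, then $\lambda_{\Ent}(G(X))\ge F_2(\lambda)$.
\end{proposition}

\begin{proof}
Put $a=2-\lambda\in[1,\sqrt2)$ and $t_*=\frac{2-a^2}{2-a}\in(0,1]$. Let $t$ be the supremum of the constants for which
\begin{equation}\label{skew}
\big(H[Y,Z]-H[Y]\big)+a\big(H[Y,Z]-H[Z]\big)\ge tH[Y,Z]
\end{equation}
holds for all $f$ and all $(Y,Z)=(v_i,v_j)$, $i\ne j$. By Lemma \ref{conn}, $t>0$. We claim that $t\ge t_*$. Given the claim, adding \eqref{skew} for the two orders of a pair gives $\lambda_{\Ent}(G_{ij})\ge2t_*/(1+a)=F_2(\lambda)$, and Lemma \ref{sides} finishes the proof.

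Suppose that $t<t_*$. Let $(W,Y,Z)$ be any ordering of $(v_0,v_1,v_2)$ and let $f=f(Y,Z)$. Put $h=H(f)$ and $\delta_U=h-H[U]$. For $U\in\{Y,Z\}$ put $B_U=H[W,U]-H[U]\ge0$. Inequality \eqref{skew} for the pair $(W,U)$ becomes
\begin{equation}\label{BU}
(1+a-t)B_U+\delta_W\ge th+(1-t)\delta_U .
\end{equation}
The hypothesis in the link of $W$ says that $H[W,Y]+H[W,Z]-2H[W]\le a\delta_W$, that is,
\begin{equation}\label{BYZ}
B_Y+B_Z+(2-a)\delta_W\le\delta_Y+\delta_Z .
\end{equation}
Put $\alpha=1/(1+a-t)$ and $\alpha'=2-a-\alpha$. Since $1+a-t_*=a/(2-a)$,
$$\frac{2-a}2\le\frac1{1+a}\le\alpha\le\frac{2-a}a\le2-a,$$
and so $0\le\alpha'\le\alpha$. Multiply \eqref{BU} by $\alpha$ for $U=Y$ and by $\alpha'$ for $U=Z$, add, and use \eqref{BYZ}. The result is
$$P(t)\delta_Y+Q(t)\delta_Z\ge(2-a)th,$$
where
$$P(t)=\frac a{1+a-t},\qquad Q(t)=2-(1-t)(2-a)-P(t).$$
We have $P(t_*)=2-a$ and $Q(t_*)=a(2-a)$. On $[0,t_*)$ we have $P'=P^2/a>0$ and $Q'=2-a-P^2/a>0$. Therefore
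$$\theta:=\max\Big\{\frac{P(t)}{2-a},\ \frac{Q(t)}{a(2-a)}\Big\}\in(0,1),$$
and $\delta_Y+a\delta_Z\ge(t/\theta)h$. So \eqref{skew} holds with $t/\theta>t$, a contradiction.
\end{proof}

\section{Entropy gaps of block dynamics}

We now deduce the second part of Theorem \ref{thmB} from the first. Part (1) gives one inequality for each square $S,\,S\cup i,\,S\cup j,\,S\cup\{i,j\}$ of subsets. We show that these inequalities make a piecewise linear extension of $S\mapsto D_S(f)$ convex. When $\Gamma=0$, this is the convexity of Lov\'asz's extension of a submodular function \cite{Lov}.

\begin{proposition}\label{convex}
Assume the hypotheses of Theorem \ref{thmB}. Fix $f$, and fix $y\in\R^I$ such that $b=Cy$ has positive entries. Then each $P_Sy$ lies in $[0,\infty)^I$, and there is a convex, positively homogeneous function $L$ on $[0,\infty)^I$ with $L(P_Sy)=D_S(f)$ for all $S\subseteq I$.
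\end{proposition}

\begin{proof}
Write $x_S=P_Sy$ and $D_S=D_S(f)$. The vector $x_S$ equals $C_S^{-1}b_S$ on $S$ and vanishes elsewhere. So it is non-negative and its support is exactly $S$. Also
\begin{equation}\label{bal}
\big(C(\Id-P_S)y\big)_k=\begin{cases}0&k\in S,\\ b_k+\Gamma_{k,S}C_S^{-1}b_S&k\notin S.\end{cases}
\end{equation}

The cones spanned by the vectors $x_S$ along chains of non-empty subsets form a barycentric subdivision of $[0,\infty)^I$. Let $L$ be linear on each cone, with $L(x_S)=D_S$. It is well defined and continuous. It suffices to prove that $L$ is convex across each wall between two maximal cones. Indeed, $L$ is then convex on every segment that avoids the cones of codimension two, and hence everywhere by continuity.

Two adjacent maximal cones come from maximal chains that agree except at one place. There one chain has $S\subset S\cup i\subset T$ and the other has $S\subset S\cup j\subset T$, where $T=S\cup\{i,j\}$. Let $\hat e_i,\hat e_j$ be the vectors $(\Id-P_S)e_i$ and $(\Id-P_S)e_j$, normalized for $\langle\cdot,\cdot\rangle_C$. Before normalization, their Gram matrix is the Schur complement of $C_T$ onto $\{i,j\}$. So $\langle\hat e_i,\hat e_j\rangle_C=-r$, where $r=R_{ij}(C_T)$.

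By \eqref{bal}, the numbers $z_i=\langle y,\hat e_i\rangle_C$ and $z_j=\langle y,\hat e_j\rangle_C$ are positive. We have $x_{S\cup i}-x_S=z_i\hat e_i$ and $x_{S\cup j}-x_S=z_j\hat e_j$, while $x_T-x_S$ is the projection of $y$ onto the span of $\hat e_i,\hat e_j$. With $t=z_j/z_i$, this gives
\begin{equation}\label{relation}
(1-r^2)(x_T-x_S)=(1+rt)(x_{S\cup i}-x_S)+(1+r/t)(x_{S\cup j}-x_S).
\end{equation}
Conditioned on $(v_k)_{k\notin T}$, the function $E_Sf$ depends only on $(v_i,v_j)$, and this pair has $\Phi$-correlation at most $r$ by Theorem \ref{thmB}(1). Lemma \ref{forms}(2) and the chain rule give
\begin{equation}\label{square}
(1-r^2)(D_T-D_S)\le(1+rt)(D_{S\cup i}-D_S)+(1+r/t)(D_{S\cup j}-D_S).
\end{equation}
Let $\ell$ be the linear function that agrees with $L$ on the first cone. Applying $\ell$ to \eqref{relation} and comparing with \eqref{square}, we get $\ell(x_{S\cup j})\le D_{S\cup j}$. So $L\ge\ell$ on the second cone, which is convexity across the wall.
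\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(2)]
By continuity, we may assume that all $\gamma_{ij}$, $i\ne j$, and all $w_{\{i\}}$ are positive. The operator $M=\sum_Sw_S(\Id-P_S)$ is positive semidefinite for $\langle\cdot,\cdot\rangle_C$. By \eqref{bal}, the matrix $CMC^{-1}$ is non-negative and its off-diagonal entries are positive. By the Perron--Frobenius theorem, the largest eigenvalue of $M$ has an eigenvector $y$ such that $Cy$ is positive. Thus $\sum_Sw_SP_Sy=\kappa y$, where $\kappa=\lambda_{\min}(\sum_Sw_SP_S)\ge0$.

The function $L$ of Proposition \ref{convex} is subadditive, so
$$\sum_Sw_SD_S(f)=\sum_Sw_SL(P_Sy)\ge L(\kappa y)=\kappa D_I(f)=\kappa H(f).$$
Finally, $\sum_iP_{\{i\}}=C$, which gives $\lambda_\Phi(X)\ge\lambda_{\min}(C)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The uniformly ordered random simplex of $X$ is the random simplex of an $(n+1)$-partite complex $\tilde X$, whose sides are copies of $X^{(0)}$. Since $\rho_\Phi<1$, the $1$-dimensional links of $\tilde X$ are connected. Hence any two entries of an ordered simplex can be exchanged along a gallery that fixes the other entries. Together with Lemma \ref{conn} for the links of $X$, this shows that $\tilde X$ has connected links.

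Apply Theorem \ref{thmB} with $\gamma_{ij}=\gamma=1-\lambda$ for $i\ne j$. A principal submatrix of size $d+1$ has least eigenvalue $1-d\gamma>0$, and its correlations are $\frac\gamma{1-(d-1)\gamma}=1-F^{d-1}(\lambda)$.
\end{proof}

\section{Examples}

\subsection{Optimality of Theorem \ref{thmB}}

As in \cite{LL}, the extremal object is a Gaussian measure. We approximate it by finite complexes that satisfy the entropy hypothesis exactly.

Let $\pi$ be the law of $N^{-1/2}$ times a sum of $N$ independent uniform signs. Let $X_N$ be the complete $(n+1)$-partite complex whose sides are copies of the support of $\pi$, with
$$\mu(x)\propto e^{x^T\Gamma x/2}\prod_i\pi(x_i).$$

\begin{lemma}
Every $1$-dimensional link of $X_N$ in the sides $i,j$ has $\rho_{\Var}\le\rho_{\Ent}\le\gamma_{ij}$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_{ij}$. The link has weights proportional to $\pi(y)\pi(z)e^{\gamma yz+s_1y+s_2z}$ for some $s_1,s_2$. The mean of $\pi$ tilted by $e^{tz}$ is $\omega(t)=\sqrt N\tanh(t/\sqrt N)$, which is $1$-Lipschitz in $t$.

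Let $\log\psi$ be $K$-Lipschitz. Then $\psi(z)e^{Kz}$ is non-decreasing and $\psi(z)e^{-Kz}$ is non-increasing. So the mean $\omega_\psi(t)$ of $\pi$ tilted by $\psi(z)e^{tz}$ lies between $\omega(t-K)$ and $\omega(t+K)$. The function $y\mapsto\log\E[\psi(Z)\mid Y=y]$ extends to real $y$ with derivative $\gamma(\omega_\psi-\omega)(s_2+\gamma y)$. It is therefore $\gamma K$-Lipschitz. The same holds with $Y$ and $Z$ exchanged.

Now let $p,q>1$ with $(p-1)(q-1)>\gamma^2$, and let $\phi,\psi$ maximize $\E\phi(Y)\psi(Z)/(\|\phi\|_p\|\psi\|_q)$. Then $\phi^{p-1}\propto\E[\psi\mid Y]$ and $\psi^{q-1}\propto\E[\phi\mid Z]$, so both functions are positive. The Lipschitz constants of their logarithms satisfy $(p-1)K_\phi\le\gamma K_\psi$ and $(q-1)K_\psi\le\gamma K_\phi$. Hence both vanish and the maximum is $1$. Apply Lemmas \ref{dual} and \ref{forms}.
\end{proof}

Since $\cosh t\le e^{t^2/2}$, we have $\int e^{\theta x^2/2}\,d\pi\le(1-\theta)^{-1/2}$ for $0\le\theta<1$. Taking $\theta>\lambda_{\max}(\Gamma)$ gives uniform integrability. By the central limit theorem, the covariance matrix of $\mu$ tends to $C^{-1}$ as $N\to\infty$. Hence $\liminf\rho_\Phi(v_i,v_j)\ge R_{ij}(C)$, and part (1) is optimal.

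For part (2), take $f(x)=\langle y,x\rangle_C$. By \eqref{bal}, $f-\langle P_Sy,x\rangle_C$ does not depend on the coordinates in $S$. So for the variance,
$$H(f)\to\langle y,y\rangle_C,\qquad D_S(f)\le\Var\langle P_Sy,x\rangle_C\to\langle y,P_Sy\rangle_C .$$
Choose $y$ to be an eigenvector for the least eigenvalue of $\sum_Sw_SP_S$. The functions $1+\varepsilon f$, with $\varepsilon\to0$, then show that part (2) is optimal for both choices of $\Phi$.

\subsection{Proof of Theorem \ref{thmC}}

We use weights $\mu(\sigma)\propto M^{-c(\sigma)}$, where $c$ is a fixed \emph{cost} with minimum $0$ and $M\to\infty$. The cost of a face is the least cost of a top simplex containing it. In a link we subtract a constant, so that the minimum is again $0$.

Testing with the indicator function of an edge $yz$ of positive cost gives
\begin{equation}\label{test}
\limsup_{M\to\infty}\lambda_{\Ent}(G(X))\le2-\frac{c(y)+c(z)}{c(yz)}.
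\end{equation}
The next lemma is a converse for bipartite graphs. We call the last fraction the \emph{ratio} of the edge.

\begin{lemma}\label{trop}
Let $G$ be a bipartite graph with exactly one edge $y_0z_0$ of cost $0$, and let $1<a\le2$. If every edge disjoint from $y_0z_0$ has ratio less than $a$, then $\lambda_{\Ent}(G)\ge2-a$ for all large $M$.
\end{lemma}

\begin{proof}
For $y\ne y_0$ and $z\ne z_0$, the assumptions give
$$|\mu(yz)-\mu(y)\mu(z)|=o\big((\mu(y)\mu(z))^{1/a}\big).$$
For large $M$ we have $\mu(y)\le\mu(y_0)$, so $\mu(y)^{1/a}|\phi(y)-\phi(y_0)|\le2\|\phi-\E\phi\|_a$. The same holds on the other side. Hence, for large $M$ and all $\phi,\psi$,
\begin{align*}
\Cov(\phi,\psi)&=\sum_{y\ne y_0,\,z\ne z_0}\big(\mu(yz)-\mu(y)\mu(z)\big)\big(\phi(y)-\phi(y_0)\big)\big(\psi(z)-\psi(z_0)\big)\\
&\le(a-1)\|\phi-\E\phi\|_a\|\psi-\E\psi\|_a .
\end{align*}
By Cauchy--Schwarz and \eqref{rx}, $\E\phi\psi\le\|\phi\|_a\|\psi\|_a$. Apply Lemma \ref{dual}(1).
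\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(1)]
The lower bound is Proposition \ref{dimtwo}; it is trivial at $\lambda=2-\sqrt2$. For the upper bound, put $a=2-\lambda\in(1,\sqrt2]$. Choose $\alpha\in(1,a)$ and an integer $K\ge2$, and put
$$r=\frac{2-\alpha}{\alpha(\alpha-1)}>1,\qquad\Sigma_k=(1+\alpha)(1+r+\dots+r^k).$$
Each of the three sides is a copy of $\{0,\dots,K\}$. The triangles are $(0,0,0)$, of cost $0$, and all triples whose largest and smallest entries differ by exactly $1$. Their costs are invariant under permutations and are given by
$$c(k,k,k+1)=\Sigma_k-r^k,\qquad c(k,k+1,k+1)=\Sigma_k\qquad(0\le k<K).$$
The $1$-skeleton is connected. We check Lemma \ref{trop} in the link of a vertex with value $k$.

If $0<k<K$, the link is a hexagon. Up to symmetry and in units of $r^{k-1}$, its edges have the following costs:
$$\begin{array}{c|cccc}\text{edge}&(k-1,k-1)&(k-1,k)&(k,k+1)&(k+1,k+1)\\ \hline\text{cost}&0&1&1+\alpha r&1+\alpha r+r\end{array}$$
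So the vertices $k-1,k,k+1$ cost $0,\,1,\,1+\alpha r$. We have $1+\alpha r=\frac1{\alpha-1}$ and $1+\alpha r+r=\frac2{\alpha(\alpha-1)}$. Hence the last two types of edge both have ratio $\alpha<a$.

If $k=0$, the link is a $4$-cycle, and the only edge disjoint from $(0,0)$ has ratio $2\alpha/(1+\alpha)<a$. If $k=K$, the link is a path of three edges, and all of them meet the cheapest edge $(K-1,K-1)$. Thus $X\in\mathcal X(2,\lambda)$ for large $M$.

An edge between two vertices of value $K$ costs $\Sigma_{K-1}$, and each of its ends costs $\Sigma_{K-1}-r^{K-1}$. By \eqref{test},
$$\limsup_{M\to\infty}\lambda_{\Ent}(G(X))\le\frac{2r^{K-1}}{\Sigma_{K-1}}\ \xrightarrow[K\to\infty]{}\ \frac{2(r-1)}{(1+\alpha)r}=\frac{2(2-\alpha^2)}{(1+\alpha)(2-\alpha)}.$$
Letting $\alpha\uparrow a$ gives $F_2(\lambda)$.

Finally, the three edges of the triangle $(K-1,K,K)$ cost $\Sigma_{K-1}$, $\Sigma_{K-1}-r^{K-1}$ and $\Sigma_{K-1}-r^{K-1}$. So the indicator function of this triangle gives the same upper bound for $\lambda_{\Ent}(X)$. Since $F_2(2-\sqrt2)=0$, the proof is complete.
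\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(2)]
Let $0<\gamma<1$, $0<\theta<\frac{2\gamma}{1+\gamma}$ and $0<\varepsilon<\frac\gamma{1-\gamma}$. Each side is a copy of $\{0,1\}$. The top simplices are the $x\in\{0,1\}^I$ with $x_0,x_1\le x_i$ for all $i\ge2$, and
$$c(x)=x_0+x_1-\theta x_0x_1+\varepsilon\sum_{i\ge2}x_i .$$
The cost is strictly increasing in each coordinate. Every link has a least top simplex, which is reached from any other by lowering first $x_0,x_1$ and then the remaining free coordinates. So the links are connected, and each has a unique cheapest top simplex.

In a $1$-dimensional link, an edge disjoint from the cheapest one must be $(1,1)$, with $(0,0)$ the cheapest. Its ratio is $\frac2{2-\theta}$, $\frac{1+2\varepsilon}{1+\varepsilon}$ or $1$, according as two, one or none of the free sides lie in $\{0,1\}$. All three numbers are less than $1+\gamma$. By Lemma \ref{trop}, $X\in\mathcal X(n,1-\gamma)$ for large $M$.

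Apply \eqref{test} to the edge $\{x_0=1,x_1=1\}$:
$$\limsup_{M\to\infty}\lambda_{\Ent}(G(X))\le\frac{2(1-\theta)}{2-\theta+(n-1)\varepsilon}.$$
As $\theta$ and $\varepsilon$ tend to their upper limits, the right-hand side tends to $1-\frac{n+1}2\gamma+O_n(\gamma^2)$.
\end{proof}

\end{document}
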